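\documentclass[10pt]{amsart}
\usepackage{amssymb}

\renewcommand{\d}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\iC}{{\mathrm i}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\Gtwo}{\operatorname{G}_2}
\newcommand{\vol}{\operatorname{vol}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\w}{\wedge}
\newcommand{\lhk}{\mathbin{\lrcorner}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
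\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Quasi-integrable 6-manifolds]
{On the existence of quasi-integrable structures\\ on compact 6-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
An almost complex structure on a closed $6$-manifold is shown to be homotopic to a strictly elliptically quasi-integrable one, in Bryant's sense, if and only if its first Chern class vanishes. Thus every closed spin $6$-manifold carries such a structure, whatever its fundamental group.

This is deduced from an $h$-principle for Donaldson's strictly mean-convex closed $\SL(3,\bbC)$-structures: they exist in every homotopy class and every cohomology class.

The corresponding approximation statement is false. The proof uses a singular fibration of the manifold by mean-convex surfaces of genus at least two, together with a gluing theorem along certain contact hypersurfaces.
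\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In~\cite{Br}, Bryant singled out a class of almost complex $6$-manifolds on which the Hermitian-Yang-Mills equations have as many local solutions as they do on a complex manifold. He called them \emph{quasi-integrable}. The principal nonintegrable case is the \emph{strictly elliptic} one, in which the Nijenhuis tensor is nowhere zero and is totally skew-symmetric for some positive definite Hermitian metric. The standard structure on~$S^6$ is an example.

Bryant's aim was to produce quasi-integrable structures on compact manifolds by Gromov's methods, so that their pseudo-holomorphic bundles could stand in for the missing complex geometry. He found that the defining equations are not even formally integrable, and the existence problem was left open.

The compact examples in the literature are special. They include the nearly K\"ahler manifolds (see~\cite{FH}), certain projectivized tangent bundles~\cite{Br}, structures on~$S^3\times S^3$~\cite{IM}, a short list of nilmanifolds~\cite{CS,FS}, and convex hypersurfaces in~$\bbR^7$. The $3$-forms from which Bryant built local examples were later studied by Donaldson~\cite{Do} as boundary values of $\Gtwo$-structures, under the name of \emph{strictly mean-convex} closed $\SL(3,\bbC)$-structures. Donaldson observed that closed $\SL(3,\bbC)$-structures without the convexity condition obey an $h$-principle.

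This article solves the existence problem in the strictly elliptic case. \emph{An almost complex structure on a closed $6$-manifold is homotopic to a strictly elliptically quasi-integrable one if and only if~$c_1=0$.} More precisely, \emph{every $\SL(3,\bbC)$-structure on a closed $6$-manifold is homotopic to a strictly mean-convex closed one, in any prescribed cohomology class.} These are Theorems~\ref{thm: qi} and~\ref{thm: main}. They apply, for instance, to the $6$-torus, to all Calabi-Yau threefolds, and to all closed spin hyperbolic $6$-manifolds.

The difficulty is that strict mean-convexity resembles a positive curvature condition. By Stokes' theorem, a solution on a closed manifold is never tamed by a symplectic form~\cite{Do}. The flat structure on the torus is therefore not a $C^0$-limit of solutions, and convex integration cannot be applied directly. Surgery in high codimension preserves the condition, but it cannot produce an aspherical manifold from a simply connected one.

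The proof has three parts. In~\S\ref{sec: hyp}, I consider hypersurfaces in the bundle of self-dual $2$-forms of a $4$-manifold. Such a hypersurface is a $4$-parameter family of surfaces in~$\bbR^3$, and it carries a natural exact $3$-form. The condition to be achieved is the positivity of a $3$-by-$3$ Hermitian matrix. If the surfaces have positive mean curvature, then a $2$-by-$2$ block of this matrix is positive.

In~\S\ref{sec: walls}, the remaining diagonal entry is made large outside many thin tubes around fibers. The $3$-form is then replaced inside the tubes. The replacement is not a small perturbation, and it works when the fibers have negative Euler characteristic. This is the main new step.

In~\S\ref{sec: constr}, a suitable singular fibration is constructed on an arbitrary spin $6$-manifold, after some connected sums that are removed at the end by surgery.

\begin{remark}[Sources]
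The product model in~\S\ref{ssec: Lambda} is Calabi's~\cite{Ca}, and the torsion-free case of Lemma~\ref{lem: hyp} is in~\cite{Do}. The geometry of closed $3$-forms on $5$-manifolds that appears in~\S\ref{ssec: gluing} was studied by Donaldson and Lehmann~\cite{DL}, with emphasis on the pseudoconvex case. Lemma~\ref{lem: bend} adapts the bending arguments of Gromov and Lawson~\cite{GL}, Lawson and Michelsohn~\cite{LM1}, and Sha~\cite{Sh}. Lemma~\ref{lem: frizz} is a version for families of the frizzing of Lawson and Michelsohn~\cite{LM2}. Rapid loops with prescribed mean come from convex integration~\cite{Gr}, the insertion of a local model along a fine net is in the spirit of Lohkamp~\cite{Lo}, and fiberwise surgery on fold maps is used in~\cite{EGM}.
\end{remark}

\section{Positive $3$-forms}

\subsection{Definitions}
A real $3$-form~$\rho$ on an oriented $6$-manifold~$M$ is \emph{definite} if, at each point, it is the imaginary part of a complex volume form for some complex structure on the tangent space. There is then a unique almost complex structure~$J$ inducing the orientation, and a unique $(3,0)$-form~$\Omega$, such that $\rho=\Im\Omega$; see~\cite[\S4.5.2]{Br}. Definiteness is an open condition, and definite forms are the same thing as $\SL(3,\bbC)$-structures. For a real $1$-form~$\xi$, define~$J\xi$ by requiring $\xi+\iC J\xi$ to have type~$(1,0)$.

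If $\d\rho=0$, then $\d\Omega$ is real, and hence has type~$(2,2)$.

\begin{definition}[Positivity]
A closed definite form~$\rho$ is \emph{positive} at a point if $\d\Omega$ is positive on every complex $2$-plane there. Equivalently, $\alpha\mapsto\d\Omega\w\iC\alpha\w\bar\alpha$ is a positive definite Hermitian form on the $(1,0)$-forms.
\end{definition}

Up to the sign of~$\rho$, this is Donaldson's strict mean-convexity. In Bryant's terms, it says that $\Re\Omega$ is positive definite. It is an open condition on the $1$-jet of~$\rho$, and it is preserved when $\rho$ is multiplied by a positive constant.

\begin{remark}[Homotopy classes]\label{rem: spin}
A definite form determines a spin structure. Since $\GL^+(6,\bbR)/\SL(3,\bbC)$ is homotopy equivalent to~$\bbR\bbP^7$, obstruction theory shows that the homotopy classes of definite forms correspond bijectively to the spin structures. Two spin structures that agree outside a tubular neighborhood of a submanifold of codimension at least~$2$ are equal, because restriction to that complement is injective on $H^1(\,\cdot\,,\bbZ_2)$. Modifications inside such neighborhoods therefore do not change the homotopy class.
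\end{remark}

\subsection{The existence theorem}

\begin{theorem}[The $h$-principle]\label{thm: main}
Let $M$ be a closed oriented $6$-manifold and let $a\in H^3(M,\bbR)$. Every definite $3$-form on~$M$ is homotopic, through definite forms, to a positive closed form in the class~$a$.
\end{theorem}

The proof occupies \S\S\ref{sec: hyp}--\ref{sec: constr}. Here are its consequences.

\begin{theorem}[Quasi-integrable structures]\label{thm: qi}
An almost complex structure~$J_0$ on a closed $6$-manifold~$M$ is homotopic to a strictly elliptically quasi-integrable one if and only if $c_1(J_0)=0$ in $H^2(M,\bbZ)$. In that case the homotopy class contains a strictly quasi-integrable $\U(3)$-structure~$(J,\eta)$ with $\eta^2$ exact.

In particular, $M$ carries a strictly elliptically quasi-integrable structure if and only if it is orientable and spin.
\end{theorem}

\begin{proof}
A strictly elliptically quasi-integrable structure has a reduction to~$\SU(3)$ by~\cite[Proposition~4]{Br}, so $c_1=0$ is necessary. Conversely, if $c_1(J_0)=0$, apply Theorem~\ref{thm: main} to the imaginary part of a nowhere zero $(3,0)$-form. The resulting positive $(2,2)$-form~$\d\Omega$ equals~$2\eta^2$ for a unique positive $(1,1)$-form~$\eta$. By~\cite[Proposition~11]{Br}, this equation implies that $(J,\eta)$ is strictly quasi-integrable. The last assertion follows from Remark~\ref{rem: spin}.
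\end{proof}

Bryant's theory of pseudo-holomorphic bundles~\cite[\S3]{Br} is thus available on every closed spin $6$-manifold, and with a balanced metric.

\begin{corollary}[Skew torsion]
Every closed spin $6$-manifold carries an $\SU(3)$-structure that is parallel for a connection with totally skew-symmetric torsion.
\end{corollary}

\begin{proof}
By~\cite{II}, an $\SU(3)$-structure~$(\omega,\Psi)$ has such a connection if there is a real $1$-form~$\theta$ with $\d(\omega^2)=\theta\w\omega^2$ and $\d\Psi\equiv\theta\w\Psi$ modulo~$\omega^2$. Take $\omega=e^f\eta$, $\Psi=e^{2f}\Omega$ and $\theta=2\,\d f$. Since $|\Psi|_\omega=e^{f/2}|\Omega|_\eta$, there is a unique~$f$ for which $\Psi$ has the standard length.
\end{proof}

\begin{remark}[The nonstrict case]
No existence result is claimed here when $c_1\ne0$, and that case has a different character. The Nijenhuis tensor of a quasi-integrable $\U(3)$-structure is a pseudo-holomorphic section of the anticanonical bundle~\cite[Proposition~9]{Br}. If it vanishes transversely, its zero locus~$S$ is an integrable complex surface, and $c_1(S)=0$ by adjunction. Then $c_1c_2(M)=c_2(S)\ge0$ by the classification of surfaces, which excludes many homotopy classes.
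\end{remark}

\section{Hypersurfaces}\label{sec: hyp}

\subsection{Hypersurfaces and closed $\Gtwo$-structures}
Let $\varphi$ be a closed $\Gtwo$-form on a $7$-manifold. Let $M=\{F=0\}$ be a hypersurface, cooriented by $\nu=\nabla F/|\d F|$. Along~$M$ one has
\be\label{eq: G2split}
\varphi=\nu^\flat\w\omega+\Im\Omega,\qquad
{\ast}\varphi=\nu^\flat\w\Re\Omega+\tfrac12\omega^2
\ee
for an $\SU(3)$-structure~$(\omega,\Omega)$. Orient~$M$ by~$\omega^3$. The pullback of~$\varphi$ is closed and definite, and the complex $2$-planes in~$TM$ are the coassociative planes tangent to~$M$.

For a symmetric bilinear form~$S$ on~$TM$, let $S^J$ be the real $(1,1)$-form with $S^J(u,Ju)=S(u,u)+S(Ju,Ju)$.

\begin{lemma}\label{lem: hyp}
For each complex $2$-plane~$P\subset TM$, regarded as a unit $4$-vector,
\be\label{eq: trace}
|\d F|\,\d\Omega(P)=\tr_P\nabla^2F-(\nabla F\lhk\d{\ast}\varphi)(P).
\ee
In particular, if $\varphi$ has constant coefficients, then
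\be\label{eq: flat}
\d\Omega=|\d F|^{-2}\,(\nabla F\lhk\varphi)\w(\nabla^2F)^J .
\ee
\end{lemma}

\begin{proof}
By~\eqref{eq: G2split}, $\d\Omega$ is the pullback of $\mathrm{Lie}_\nu({\ast}\varphi)-\nu\lhk\d{\ast}\varphi$. The form~${\ast}\varphi$ attains its maximum over all unit simple $4$-vectors, at all points, on~$P$. Hence $(\nabla_\nu{\ast}\varphi)(P)=0$, and ${\ast}\varphi$ vanishes on three vectors of~$P$ together with a normal vector to~$P$. The Lie derivative therefore takes the value $\tr_P\nabla\nu$ on~$P$. This is~\eqref{eq: trace}. Equation~\eqref{eq: flat} follows, because $(\omega\w S^J)(P)=\tr_PS$ and a $(2,2)$-form is determined by its values on complex $2$-planes.
\end{proof}

\subsection{Bending and surgery}
The next lemma will be applied both to~\eqref{eq: trace} and to the mean curvature of surfaces.

Work on a compact region in $\bbR^k\times\bbR^m$, with coordinates~$(z,y)$ and any Riemannian metric. Suppose given a compact family of tangent planes~$P$ of dimension greater than~$k$, and operators
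\[
\cL_PG=\tr_P\nabla^2G+T_P(\d G),
\]
where the linear function~$T_P$ depends continuously on~$P$. Call a regular level set $\{G=0\}$ \emph{$\cL$-convex} if $\cL_PG>0$ for each plane of the family that is tangent to it.

\begin{lemma}[Bending]\label{lem: bend}
Let $F=F(z)$ and suppose that $\{F=0\}$ is regular and $\cL$-convex. Given $U>0$, for all small~$R>0$ there is a smooth function~$h$ on~$(0,\infty)$ with
\[
h=0\ \text{on }[R,\infty),\qquad -U\le h'<0\ \text{on }(0,R),\qquad h'=-U\ \text{near }0,
\]
and with the following property. For every constant~$t$, if $\varrho=(|y|^2+t^2)^{1/2}$, then $\{F-h(\varrho)=0\}$ is $\cL$-convex where $\varrho>0$. The choices can be made uniformly for compact families of data.

If $U$ is large, one can instead alter~$h$ near~$0$ so that $h'<0$ and $h(\varrho)\to\infty$ as $\varrho\to0$.
\end{lemma}

\begin{proof}
Put $G=F-h(\varrho)$ and $u=-h'$; the function~$u$ will be nonincreasing. Then
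\[
\d G=\d F+u\,\d\varrho,\qquad \nabla^2G=\nabla^2F+u\,\nabla^2\varrho+u'\,\d\varrho^2 .
\]
On a tangent plane~$P$, the $k+1$ forms $\d z_i$ and $y\cdot\d y$ satisfy the nontrivial relation $\d G=0$. As $\dim P>k$, the plane contains a nonzero vector of~$\bbR^m$ perpendicular to~$y$. The Euclidean Hessian of~$\varrho$ is nonnegative and has eigenvalue~$1/\varrho$ on such vectors. Thus $\cL_P\varrho\ge 2c/\varrho$ for small~$\varrho$, with a constant~$c>0$.

By compactness there are $u_0,c_0>0$ such that $\cL_PF\ge c_0$ wherever $u\le u_0$, since there $F=h(\varrho)$ and $\d F|_P$ are small. Where $u\ge u_0$, one has $\cL_PF+cu/\varrho\ge c_0$ if $R$ is small. In either case
\be\label{eq: bend}
\cL_PG\ge c_0+cu/\varrho+u'\,\bigl|\d\varrho|_P\bigr|^2 .
\ee
Choose $c_1$ with $|\d\varrho|^2\le c_1$. As $\varrho$ decreases from~$R$, let $u$ leave~$0$ with $|u'|<c_0/c_1$. Then let it follow a multiple of~$\varrho^{-\gamma}$, where $0<\gamma<c/c_1$, until it reaches~$U$, and keep it constant thereafter. The right side of~\eqref{eq: bend} is positive, and it remains so when the corners of~$u$ are rounded.

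Finally, $\d\varrho|_P=-\d F|_P/u$. So, if $U$ is large and $u$ is continued beyond the value~$U$ as a multiple of~$1/\varrho$, the last term of~\eqref{eq: bend} is $O(1/(u\varrho))$ and is dominated by~$cu/\varrho$. With this choice $h\to\infty$.
\end{proof}

\begin{proposition}[Surgery]\label{prop: surgery}
Let $\rho$ be a positive closed form on a closed $6$-manifold~$M$, and let $S\subset M$ be an embedded sphere of dimension $1$ or~$2$. For a suitable normal framing, the result of surgery on~$S$ carries a positive closed form that agrees with~$\rho$ outside a given neighborhood of~$S$.
\end{proposition}

\begin{proof}
Complete $\Omega$ to an $\SU(3)$-structure~$(\omega,\Omega)$. For small~$\delta$, the form $\varphi=\rho+\d(s\omega)$ is a closed $\Gtwo$-form on $M\times(-\delta,\delta)$, where $s$ is the second coordinate.

Since $M$ is spin, the normal bundle of~$S$ is trivial. Put $k=\dim S+1$ and attach an open $k$-handle along~$S$ on the side $s>0$. Use coordinates $(z,y)\in\bbR^k\times\bbR^{7-k}$ on the handle such that $F=1-|z|^2$ equals~$s$ on the overlap. As $\GL^+(7,\bbR)/\Gtwo\simeq\bbR\bbP^7$, the only obstruction to extending~$\varphi$ over the handle as a $\Gtwo$-form occurs for $k=2$. It vanishes for the framing over which the spin structure extends.

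Let $\varphi'$ be an extension, and let $\mathsf h$ be the homotopy operator of the contraction $y\to0$. The $4$-form~$\d\varphi'$ pulls back to zero on the core, so $\varphi'-\mathsf h(\d\varphi')$ is closed. It equals~$\varphi$ near $s=0$ and equals~$\varphi'$ along the core. Hence it is a closed $\Gtwo$-form on a neighborhood of the union of~$M$ and the core.

Apply the last part of Lemma~\ref{lem: bend}, with $t=0$, to the operators~\eqref{eq: trace} and the coassociative planes, whose dimension is $4>k$. The hypersurface $\{F=h(|y|)\}$ is the result of the surgery.
\end{proof}

\subsection{Hypersurfaces in the bundle of self-dual forms}\label{ssec: Lambda}
On $\bbR^4$, with coordinates $w=(w_0,\dots,w_3)$, let $\omega_i=\d w_0\w\d w_i+\d w_j\w\d w_k$, where $(i,j,k)$ is a cyclic permutation of~$(1,2,3)$. For a unit vector $n\in\bbR^3$, the form $\omega_n=\sum n_i\omega_i$ is the K\"ahler form of a complex structure~$I_n$. If $(e_1,e_2,n)$ is an oriented orthonormal basis, then $\omega_{e_1}+\iC\omega_{e_2}$ has type~$(2,0)$ for~$I_n$. On $\bbR^3\times\bbR^4$ set
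\be
\varphi_\tau=\textstyle\sum\d x_i\w\omega_i-\tau\,\d x_1\w\d x_2\w\d x_3 .
\ee
For $\tau>0$ this is a $\Gtwo$-form, with metric $\tau^{2/3}|\d x|^2+\tau^{-1/3}|\d w|^2$. If $F_x$ and~$F_w$ denote the Euclidean partial gradients, then \eqref{eq: flat} reads
\be\label{eq: tau}
\d\Omega=\Bigl(\frac{F_x+\tau F_w}{|F_x|^2+\tau|F_w|^2}\lhk\varphi_\tau\Bigr)\w(\nabla^2F)^J .
\ee

Now let $X$ be an oriented Riemannian $4$-manifold, and let $\beta$ be the tautological $2$-form on the total space of~$\Lambda^+X$. In a local frame of the standard form, $\beta=\sum x_i\omega_i$ and $\d\beta=\sum\nabla x_i\w\omega_i$. So $\d\beta$ is pointwise equivalent to~$\varphi_0$, and the forms
\be\label{eq: G2onE}
\d\beta-\tau\,\nabla x_1\w\nabla x_2\w\nabla x_3\qquad(\tau>0)
\ee
are $\Gtwo$-forms. They serve to orient cooriented hypersurfaces. The pair $(\Lambda^+X,\beta)$ depends only on the conformal structure of~$X$.

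Write a cooriented immersion of a $6$-manifold as $\iota=(\pi,x):M\to\Lambda^+X$, where $\pi:M\to X$ and $x$ is a section of~$\pi^*\Lambda^+X$. The letter~$F$ will denote a local defining function that increases in the direction of the coorientation. The critical set of~$\pi$ is $C=\{F_x=0\}$. Away from~$C$, the fibers of~$\pi$ are immersed surfaces in Euclidean $3$-spaces, with unit normal $n=F_x/|F_x|$. Let $H$ be the sum of their principal curvatures, with the sign for which $H=2$ on the unit sphere with its outward normal.

\begin{lemma}\label{lem: regular}
On $M\setminus C$ the form $\iota^*\d\beta$ is definite, and the following hold.
\begin{enumerate}
\item[(a)] The map $\d\pi$ is complex linear from~$J$ to~$I_n$. In particular, the fibers are complex curves.
\item[(b)] One has $\d\Omega=|F_x|^{-1}\,\omega_n\w(\nabla^2F)^J+T$, where $T$ depends smoothly on the $1$-jet of~$F$ alone. In $\bbR^3\times\bbR^4$, $T=0$.
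\item[(c)] On a complex $2$-plane that contains the tangent plane of the fiber, $\d\Omega$ has the sign of~$H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\sigma_a=e_a\cdot\nabla x$. On~$TM$ the form $n\cdot\nabla x$ is a pullback from~$TX$, so $(n\cdot\nabla x)\w\omega_n=\zeta\w\omega_{e_1}$ for a unique $\zeta\in T^*X$. Thus
\[
\iota^*\d\beta=\Re\bigl((\sigma_1+\zeta-\iC\sigma_2)\w(\omega_{e_1}+\iC\omega_{e_2})\bigr).
\]
This form is definite, and $\d\pi$ takes $J$ to~$\pm I_n$. The sign is~$+$, because $\omega_n/|F_x|$ is the limit as $\tau\to0$ of the first factor in~\eqref{eq: tau}, which is a positive $(1,1)$-form. This proves~(a). The complex orientation of a fiber is given by $\d A=\sigma_2\w\sigma_1$.

In the flat case, (b) is the limit of~\eqref{eq: tau}. In general, $\d\Omega$ is affine in the second derivatives of~$F$, and its linear part depends only on the values of $\d\beta$ and~$\d F$ at the point. The linear part is therefore the same as in the flat case.

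For~(c), let $\Sigma\to\bbR^3$ be a cooriented immersed surface, and write
\be\label{eq: product}
\rho_\Sigma=\textstyle\sum\d x_i\w\omega_i\quad\text{on }\Sigma\times\bbR^4 .
\ee
By~(b), this form has $\d\Omega=H\,\d A\w\omega_n$, so (c) holds for it. In general, take local product coordinates~$(z,w)$ on~$M$, with $w$ normal coordinates on~$X$, and let $m_r(z,w)=(z,rw)$. If $\Sigma$ is the fiber over $w=0$, then
\be\label{eq: rescale}
r^{-2}m_r^*\,\iota^*\d\beta\longrightarrow\rho_\Sigma\quad\text{in }C^\infty\text{ as }r\to0 .
\ee
At $w=0$, the value of $r^{-2}m_r^*\d\Omega$ on a real $4$-plane containing~$T\Sigma$ does not depend on~$r$. So (c) follows from the product case.
\end{proof}

\begin{lemma}\label{lem: inner}
Let $\Sigma\to\bbR^3$ be a closed immersed surface with $H>0$, and let $R>0$. For small $\delta>0$, the pullback of~$\varphi_0$ by
\be\label{eq: inner}
(z,w)\mapsto\bigl(x(z)-\delta|w|^2n(z),\,w\bigr)
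\ee
is positive on $\Sigma\times\{|w|\le R\}$.
\end{lemma}

\begin{proof}
A defining function is $F+\delta|w|^2$, where $F(x)$ is the signed distance from a sheet of~$\Sigma$. So $\d\Omega=\omega_n\w(\nabla^2F)^J+8\delta\vol_{\bbR^4}$. Take a complex basis $u_0,u_1,u_2$ of the tangent space, with $u_0$ a unit vector tangent to the fiber, and with $u_1,u_2$ within~$O(\delta)$ of~$\bbR^4$ and projecting to a unitary basis. The Hermitian matrix of~$(\nabla^2F)^J$ has entries $S_{00}=H+O(\delta)$, $S_{0j}=O(\delta)$ and $S_{jk}=O(\delta^2)$ for $j,k\ge1$. In the basis $u_0\w u_1$, $u_0\w u_2$, $u_1\w u_2$, the Hermitian matrix of~$\d\Omega$ then has diagonal entries $S_{00}$, $S_{00}$, $8\delta+O(\delta^2)$, and its other entries are~$O(\delta)$. It is positive definite for small~$\delta$.
\end{proof}

\subsection{Critical points}
Along~$C$ the form $\iota^*\d\beta$ is not definite. This will be repaired by restoring a small multiple of the second term of~$\varphi_\tau$.

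\begin{lemma}\label{lem: cone}
There is a constant $\varepsilon_0\in(0,1)$ with the following property. Let $Q$ be a quadratic form on~$\bbR^3$ whose eigenvalues $q_1\ge q_2\ge q_3$ satisfy
\be\label{eq: admissible}
q_2>0,\qquad q_3>-\varepsilon_0q_2 .
\ee
Let $\zeta\in\bbR^4$, $v\in\bbR^3$ and $\tau\ge0$ satisfy $|\zeta|=1$ and $|v|^2+\tau=1$. Then the pullback of~$\varphi_\tau$ to $\{v\cdot x+\zeta\cdot w+\frac12Q(x,x)=0\}$ is positive at the origin.
\end{lemma}

\begin{proof}
Formula~\eqref{eq: tau} is continuous on this compact set of parameters and is linear in~$Q$. It gives a semipositive form when $Q\ge0$.

Suppose that $Q\ge0$ has rank~$2$, with kernel spanned by the unit vector~$e$. The kernel of~$Q$ on the tangent space of the hypersurface is a hyperplane~$P$ in $\bbR e\oplus\bbR^4$, and $P\ne\bbR^4$ because $\zeta\ne0$. On $\bbR e\oplus\bbR^4$ one has $\varphi_\tau=(e\cdot\d x)\w\omega_e$, which vanishes on no hyperplane except~$\bbR^4$. So $P$ is not complex, and the kernel $P\cap JP$ of~$Q^J$ is a complex line~$\ell$.

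If $\tau>0$, the first factor in~\eqref{eq: tau} is positive, and hence so is the product. If $\tau=0$, the first factor is semipositive, and its kernel is the tangent plane of the fiber. This differs from~$\ell$, since $\ell\cap\bbR^3\subset\bbR e$. The product of two semipositive $(1,1)$-forms of rank~$2$ with different kernels is positive.

By compactness, positivity persists for all~$Q$ with eigenvalues $1,1,-\varepsilon_0$ if $\varepsilon_0$ is small. A form satisfying~\eqref{eq: admissible} is a positive multiple of one of these plus a nonnegative form.
\end{proof}

\begin{definition}[Admissibility]
A quadratic form on a Euclidean $3$-space is \emph{admissible} if it satisfies~\eqref{eq: admissible}.
\end{definition}

This is an open condition. At a point of~$C$, the fiberwise Hessian~$F_{xx}$ is defined up to a positive factor, so it makes sense to ask that it be admissible. In that case its trace on every $2$-plane is positive, and so $H>0$ at all nearby regular points.

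Fix a $2$-form~$\mu$ on~$\Lambda^+X$ such that $\d\mu$ restricts to the volume form on each fiber, for example $\frac13\sum x_i\,\nabla x_j\w\nabla x_k$, summed cyclically.

\begin{lemma}\label{lem: critical}
Let $F_j$ be functions vanishing at points $p_j\in\Lambda^+X$. Suppose that their $2$-jets at~$p_j$ converge to a jet with $F_x=0$, $\d F\ne0$ and $F_{xx}$ admissible. Let $\tau_j\ge0$ tend to~$0$, with $\tau_j>0$ whenever $(F_j)_x(p_j)=0$. Then, for large~$j$, the pullback of $\d(\beta-\tau_j\mu)$ to $\{F_j=0\}$ is positive at~$p_j$.
\end{lemma}

\begin{proof}
Use a standard frame of~$\Lambda^+X$ and coordinates~$w$ adapted to it at the limit point. Positivity at~$p_j$ depends only on the $2$-jet of~$F_j$. So one may assume that $F_j$ is a quadratic polynomial with $|(F_j)_w(p_j)|=1$. Put $\epsilon_j^2=|(F_j)_x(p_j)|^2+\tau_j$ and substitute
\[
x=x(p_j)+\epsilon_jx',\qquad w=w(p_j)+\epsilon_j^2w' .
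\]
Every subsequence has a further subsequence along which, in~$C^\infty$ on compact sets,
\[
\epsilon_j^{-2}F_j\to v\cdot x'+\zeta\cdot w'+\tfrac12Q(x',x'),\qquad
\epsilon_j^{-5}\,\d(\beta-\tau_j\mu)\to\varphi_\tau .
\]
Here $v,\zeta,\tau,Q$ satisfy the hypotheses of Lemma~\ref{lem: cone}. Since positivity is open, the claim follows.
\end{proof}

In particular, suppose that $C$ is compact and $F_{xx}$ is admissible along it. Then $C$ has a neighborhood~$N$ such that $\iota^*\d\beta$ is positive on $N\setminus C$ and $\iota^*\d(\beta-\tau\mu)$ is positive on~$N$ for all small $\tau>0$.

\section{Walls}\label{sec: walls}

\subsection{Gluing}\label{ssec: gluing}
Let $\rho_0$ be a closed definite form near a compact hypersurface $Y=\{t=0\}$ without boundary. Let $\theta$ be the pullback of~$J\d t$ to~$Y$. Its kernel $\cD=TY\cap JTY$ is a field of complex $2$-planes.

\begin{definition}[Walls]
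The hypersurface~$Y$ is a \emph{wall} for~$\rho_0$ if $\d\Omega_0>0$ and $\d\theta\w\d\theta<0$ on~$\cD$, with respect to the complex orientation.
\end{definition}

\begin{remark}[Corners]\label{rem: corner}
The following elementary fact will be used twice. Suppose that a section~$B$ of a vector bundle over $Y\times(-1,1)$ is~$C^1$, and is smooth on $t\le0$ and on $t\ge0$. Its two $2$-jets at a point~$(y,0)$ differ only in~$\partial_t^2B$. Convolve~$B$ in~$t$ at a scale much smaller than~$\delta$, and patch the result to~$B$ with a cutoff function. This gives a smooth section equal to~$B$ for $|t|\ge\delta$. For $|t|\le\delta$, its $2$-jet at~$(y,t)$ lies within~$o(1)$, as $\delta\to0$, of the segment joining those two jets. Thus an open condition that is convex in~$\partial_t^2B$ survives wherever it held on both sides.
\end{remark}

\begin{proposition}[Gluing along a wall]\label{prop: wall}
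Let $Y$ be a wall for~$\rho_0$. Let $\rho_-$ and~$\rho_+$ be closed forms that are sufficiently $C^\infty$-close to~$\rho_0$ on a fixed collar of~$Y$, are cohomologous to~$\rho_0$ there, and are positive along~$Y$. Then, for small~$\delta>0$, there is a closed form that equals~$\rho_-$ for $t\le-\delta$, equals~$\rho_+$ for $t\ge\delta$, and is positive for $|t|\le\delta$.
\end{proposition}

\begin{proof}
The plan is to build a positive neck that begins and ends with the value of~$\rho_0$ along~$Y$. Openness will then absorb the differences $\rho_\pm-\rho_0$.

The form~$\theta$ is a contact form. Let $v$ be its Reeb field, and identify $\Lambda^2\cD^*$ with the $2$-forms on~$Y$ that annihilate~$v$. Choose the product structure of the collar so that $\partial_t=-Jv$ along~$Y$. There one has
\[
\Omega_0=(\d t+\iC\theta)\w(a+\iC b_0),\qquad\rho_0=\theta\w a+\d t\w b_0,
\]
with $a,b_0\in\Lambda^2\cD^*$. Give $\Lambda^2\cD^*$ the inner product of signature~$(3,3)$ defined by $p\w q=\langle p,q\rangle\,a^2$. Then $a$ and~$b_0$ are orthonormal. Put $L=\d\theta$. Since $\theta\w a$ is closed, $\langle L,a\rangle=0$. Since $\Re\Omega_0$ pulls back to $-\theta\w b_0$ on~$Y$, the wall conditions are
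\[
\langle L,b_0\rangle<0,\qquad\langle L,L\rangle<0 .
\]

Write $b_0=c\,e_1+uL$, where $\langle e_1,L\rangle=0$, $\langle e_1,e_1\rangle=1$ and $c>0$. The orthogonal complement of $a,e_1,L$ has signature~$(1,2)$ and consists of $(1,1)$-forms. Its unit vectors that are positive $(1,1)$-forms make up one sheet of a hyperboloid, which is contractible. Choose a smooth field~$e_2$ of such vectors, and set
\be
b(s)=c\,(\cos s\;e_1-\sin s\;e_2)+uL,\qquad
\tilde b(s)=b(s)+(1-\cos s)\,\d u\w\theta .
\ee
These loops start at~$b_0$ and have the following properties.

First, $a$ and~$b(s)$ are orthonormal. So $\theta\w a+\d t\w b(s)$ is definite, with $(3,0)$-form $(\d t+\iC\theta)\w(a+\iC b(s))$. Replacing $b$ by~$\tilde b$ amounts to a linear shear that fixes~$TY$ and adds a vector of~$\cD$ to~$\partial_t$. For either form, $\Re\Omega$ restricts to $-\theta\w b(s)$ on~$TY$.

Second, $-b'(s)$ is orthogonal to $a$ and~$b(s)$ and has positive square. It is therefore a definite $(1,1)$-form for the complex structure that $a+\iC b(s)$ defines on~$\cD$. It is positive at $s=0$, and hence for all~$s$.

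Third, $\langle L,b(s)\rangle=\langle L,b_0\rangle<0$, and the mean of~$\tilde b$ is the closed form~$\d(u\theta)$.

On $Y\times[0,2\pi\epsilon]$, put $s=t/\epsilon$ and
\be
\rho^\epsilon=\theta\w a+\d\Bigl(\epsilon\int_0^{s}\tilde b\Bigr)
=\theta\w a+\d t\w\tilde b(s)+\epsilon\,\d_Y\!\int_0^{s}\tilde b .
\ee
This form is closed, and it equals $\theta\w a+\d t\w b_0$ at both ends. It is definite for small~$\epsilon$, and its $(3,0)$-form depends smoothly on $(y,s,\epsilon)$. Consequently
\[
\d\Omega^\epsilon=-\epsilon^{-1}\,\d t\w\theta\w b'(s)+O(1),\qquad
\d\Omega^\epsilon|_{TY}=-\d_Y\bigl(\theta\w b(s)\bigr)+O(\epsilon).
\]
Complete $\alpha^1=\d t+\iC J\d t=\d t+\iC\theta+O(\epsilon)$ locally to a basis of $(1,0)$-forms depending smoothly on~$(y,s,\epsilon)$. Let $(h_{jk})$ be the Hermitian matrix of $\d\Omega^\epsilon\w\iC\alpha^j\w\overline{\alpha^k}$. The entry~$h_{11}$ involves only $\d\Omega^\epsilon|_{TY}$, and it tends to a positive multiple of $-\langle L,b_0\rangle$. The entries $h_{12}$ and~$h_{13}$ are bounded. By the second property, the remaining $2$-by-$2$ block is bounded below by a positive multiple of~$\epsilon^{-1}$. So $\rho^\epsilon$ is positive for small~$\epsilon$. Fix such an~$\epsilon$, with $2\pi\epsilon$ less than the width of the collar. It depends only on~$\rho_0$.

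By Hodge theory on~$Y$ and integration in~$t$, one has $\rho_\pm=\rho_0+\d\gamma_\pm$, where $\gamma_\pm(t)$ are small $2$-forms on~$Y$. Let $\chi(t)$ equal~$0$ near~$0$ and $1$ near~$2\pi\epsilon$. If $\rho_\pm$ are close enough to~$\rho_0$, then
\[
\rho^\epsilon+\d\bigl((1-\chi)\,\gamma_-(t)+\chi\,\gamma_+(t-2\pi\epsilon)\bigr)
\]
is still positive. Its values at the two ends are those of $\rho_-$ and~$\rho_+$ along~$Y$.

Cut the collar along~$Y$ and insert this neck between $\rho_-$ and~$\rho_+$. The result is a continuous, piecewise smooth form~$\rho$. Near each seam it is a closed form pulled back from~$Y$ plus~$\d B$, where $B=\int(\partial_t\lhk\rho)\,\d t$. Since $\d\Omega$ is affine in~$\partial_t^2B$, Remark~\ref{rem: corner} smooths the seams without loss of positivity. A reparametrization of~$t$ finishes the proof.
\end{proof}

\subsection{Tubes around surfaces of higher genus}

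\begin{proposition}[Filling]\label{prop: fill}
Let $\Sigma\to\bbR^3$ be a closed connected immersed surface with $H>0$ and genus at least~$2$. There are a number $R>1$ and a $C^\infty$-neighborhood of~$\rho_\Sigma$ on $\Sigma\times\{|w|\le R\}$ with the following property. Every closed form in this neighborhood that is positive where $|w|\ge1$ agrees near the boundary with a closed form that is positive everywhere.
\end{proposition}

\begin{proof}
Let $K$ be the Gauss curvature of~$\Sigma$. Its mean value~$\bar K$ is negative, by the Gauss--Bonnet theorem. Solve $2\Delta u=K-\bar K$ with $u>0$, where $\Delta=\tr\nabla^2$, and take $R>\max e^u$. I claim that the zero set~$Y$ of $t=\log|w|-u$ is a wall for~$\rho_\Sigma$.

Identify $Y$ with $\Sigma\times S^3$. The forms $\eta_i=I_i\,\d\log|w|$ on~$S^3$ satisfy $\d\eta_i=2\,\eta_j\w\eta_k$. Write $\eta_e=\sum e_i\eta_i$ for $e\in\bbR^3$. Then $\theta=\eta_n-J\d u$. At a given point, let $e_1,e_2$ be principal directions, with principal curvatures $\kappa_1,\kappa_2$. Then
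\[
\d\theta=\kappa_1\,\sigma_1\w\eta_{e_1}+\kappa_2\,\sigma_2\w\eta_{e_2}
+2\,\eta_{e_1}\w\eta_{e_2}-(\Delta u)\,\d A .
\]
Since $\d A=\sigma_2\w\sigma_1$, this gives
\be
\d\theta\w\d\theta=2(K-2\Delta u)\,\d A\w\eta_{e_1}\w\eta_{e_2}
=2\bar K\,\d A\w\eta_{e_1}\w\eta_{e_2}.
\ee
The form $\d A\w\eta_{e_1}\w\eta_{e_2}$ is positive on~$\cD$, because its product with $\d t\w J\d t$ is the positive volume form $\d A\w\d\log|w|\w\eta_n\w\eta_{e_1}\w\eta_{e_2}$. The same calculation shows that $\d\Omega=H\,\d A\w\omega_n$ is positive on~$\cD$. This proves the claim.

Now apply Proposition~\ref{prop: wall}. Take $\rho_+$ to be the given form, and take $\rho_-$ to be the form of Lemma~\ref{lem: inner} with $\delta$ small. The cohomological hypothesis holds because $H^3(\Sigma\times\bbR^4)=0$.
\end{proof}

\subsection{A criterion for existence}

\begin{theorem}[Mean-convex fibrations]\label{thm: criterion}
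Let $M$ be a closed oriented $6$-manifold, let $M^\circ\subset M$ be open, and let $X$ be a closed connected oriented Riemannian $4$-manifold. Let $\iota=(\pi,x):M^\circ\to\Lambda^+X$ be a cooriented immersion that induces the given orientation and has compact critical set~$C$. Assume that $\iota^*\beta$ extends to a smooth $2$-form~$\beta_M$ on~$M$, and that:
\begin{enumerate}
\item[(a)] $F_{xx}$ is admissible along~$C$, and $H>0$ on $M^\circ\setminus C$;
\item[(b)] $\pi$ is proper over the complement of a compact set $\Gamma\supset\pi(C)$ of measure zero;
\item[(c)] there is a compact set $G'\supset M\setminus M^\circ$ such that $\d\beta_M$ is positive on $G'\setminus C$, and every component of a fiber over $X\setminus\Gamma$ either lies in~$G'$ or has genus at least~$2$.
\end{enumerate}
Then $M$ carries an exact positive form. On $M\setminus C$ it defines the same spin structure as~$\d\beta_M$.
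\end{theorem}

\begin{proof}
\emph{Step 1: moving the fibers.}
The set of points of $M\setminus C$ where $\d\beta_M$ is not positive is compact, by Lemma~\ref{lem: critical}, and it misses~$G'$. Choose $\chi\ge0$ equal to~$1$ on this set and compactly supported in $M\setminus(G'\cup C)$. For a small function~$f$ on~$X$, let
\[
\iota_f=\bigl(\pi,\;x-\chi\,(f\circ\pi)\,n\bigr).
\]
I claim that there are constants $A,\delta>0$ such that, if $\|f\|_{C^1}\le\delta$, then $\iota_f$ still has $H>0$, and $\iota_f^*\d\beta$ is positive at every point of $\operatorname{supp}\chi$ over which $\Delta f\ge A$.

A defining function for~$\iota_f$ is $F+\chi f$, where $F$ is the fiberwise signed distance and $\chi$ is extended to be constant along normal lines. For every~$n$, one has $\omega_n\w(\nabla^2f)^{I_n}=(\Delta f)\vol_X$. By Lemma~\ref{lem: regular}(a) and~(b), therefore,
\be
\d\Omega_f=\Theta_f+c_f\,\chi\,\pi^*\bigl((\Delta f)\vol_X\bigr).
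\ee
Here $\Theta_f$, $c_f$ and the almost complex structure depend only on the $1$-jet of~$f$, and they tend uniformly on $\operatorname{supp}\chi$ to $\d\Omega$, $1$ and~$J$ as $\|f\|_{C^1}\to0$.

The form $\pi^*\vol_X$ is nonnegative on complex $2$-planes. It vanishes only on those containing the tangent plane of the fiber, and on those $\d\Omega>0$ by Lemma~\ref{lem: regular}(c). Where $\chi\ne1$, the form~$\d\Omega$ is already positive. By compactness, $\d\Omega+A\chi\,\pi^*\vol_X$ is positive on $\operatorname{supp}\chi$ for some~$A$. The claim follows by openness, since increasing~$\Delta f$ adds a semipositive form.

\emph{Step 2: the choice of~$f$.}
Let $\psi:X\to[0,1]$ equal~$1$ near~$\Gamma$ and have support of very small measure. Let $f_1$ be the solution with mean zero of $\Delta f_1=(A+3)(\psi-\bar\psi)$, where $\bar\psi$ is the mean of~$\psi$. By the $W^{2,p}$ estimate with $p>4$, one may arrange that
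\[
\|f_1\|_{C^1}\le\delta/2,\qquad\Delta f_1\ge-1\ \text{on }X,\qquad\Delta f_1\ge A+2\ \text{near }\Gamma .
\]
The set $X_0=\{\Delta f_1\le A+1\}$ is compact and misses~$\Gamma$. Near it, $\pi$ is a fiber bundle with closed fibers.

Apply Proposition~\ref{prop: fill} to the components of genus at least~$2$ of the fibers of~$\iota_{f_1}$ over~$X_0$. By compactness, finitely many of the resulting neighborhoods contain, in local trivializations, the forms~$\rho_\Sigma$ of all these components. Let $R$ be the largest of the corresponding radii.

Choose a compactly supported radial function~$g$ on~$\bbR^4$ such that $\Delta g\ge0$ for $|w|\ge1/(3R)$ and $\Delta g\ge1$ for $1/(3R)\le|w|\le1$. This is possible because any compactly supported radial function with integral zero is the Laplacian of a compactly supported radial function. For small $d>0$, let $\{w_i\}$ be a maximal $d$-separated subset of~$X_0$, and set
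\[
f=f_1+(A+2)\,d^2\sum_i g\bigl(d^{-1}\exp_{w_i}^{-1}(\cdot)\bigr),\qquad r=d/(3R).
\]
The number of terms that are nonzero at any one point is bounded independently of~$d$. So, for small~$d$, one has $\|f\|_{C^1}\le\delta$, and $\Delta f\ge A$ outside the balls of radius~$r$ about the~$w_i$. The balls of radius~$Rr$ about the~$w_i$ are disjoint and miss~$\Gamma$.

\emph{Step 3: filling.}
By Step~1, the only regular points where $\iota_f^*\d\beta$ can fail to be positive lie over the balls of radius~$r$, in fiber components of genus at least~$2$. Rescale over the ball of radius~$Rr$ about~$w_i$, as in~\eqref{eq: rescale}. In the rescaled coordinates, $f-f_1$ is $O(d^2)$ with all its derivatives. Hence the rescaled form differs by~$O(d)$ in every $C^k$ norm, uniformly in~$i$, from the form~$\rho_\Sigma$ of the fiber of~$\iota_{f_1}$ over~$w_i$.

For small~$d$, Proposition~\ref{prop: fill} therefore applies in each of these tubes, and gives a closed form~$\rho'$ that is positive on $M\setminus C$ and equals $\iota^*\d\beta$ near~$C$. It is exact, because $H^3_c(\Sigma\times\bbR^4)=0$. The spin structure is unchanged, by Remark~\ref{rem: spin}.

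\emph{Step 4: the critical set.}
Let $\chi'$ be compactly supported in~$M^\circ$ and equal to~$1$ near~$C$. For small $\tau>0$, the exact form $\rho'-\tau\,\d(\chi'\iota^*\mu)$ is positive on a fixed neighborhood of~$C$, by Lemma~\ref{lem: critical}. It is positive on the compact complement of that neighborhood by openness.
\end{proof}

\section{Construction of the fibration}\label{sec: constr}

From now on, $M$ is a closed connected oriented $6$-manifold with a given definite $3$-form. A map $\pi:M\to X$ is a \emph{fold map} if, near each critical point, it has the form $(c,y)\mapsto(c,q(y))$, where $c,y\in\bbR^3$ and $q$ is a nondegenerate quadratic form. Its critical set is a closed $3$-dimensional submanifold. Each component is a \emph{definite} or an \emph{indefinite} fold, according to the type of~$q$.

Two known $h$-principles will be used. The first is due to Ando~\cite[Theorem~0.1]{An}, who built on work of Eliashberg. A section of the bundle of $2$-jets of maps $M\to X$ that consists of regular jets and fold jets is homotopic, through such sections, to the $2$-jet of a fold map.

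The second is Gromov's theorem on open ample relations~\cite[\S2.4]{Gr}, in the following special case. Let $\pi$ be a submersion with $2$-dimensional fibers. Then every bundle monomorphism $\ker\d\pi\to\pi^*\Lambda^+X$ is homotopic to the fiberwise derivative of a section~$x$. This holds relative to any closed set near which a solution is already given. The relation is ample because each principal slice is empty, or all of~$\bbR^3$, or the complement of a line in~$\bbR^3$.

\subsection{An immersion with folds}

\begin{proposition}\label{prop: fold}
There is a cooriented immersion $\iota=(\pi,x):M\to\Lambda^+S^4$ such that $\pi$ is a fold map and $\iota^*\d\beta$ induces the given orientation and spin structure on $M\setminus C$.

Moreover, the union~$C_0$ of the definite folds has a neighborhood $C_0\times\{|x|\le a\}$ on which $\iota$ is the hypersurface
\be\label{eq: deffold}
t+|x|^2=0
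\ee
over an immersion $j:C_0\times(-\delta,\delta)\to S^4$, cooriented by the left side. Here $t$ is the coordinate on the interval, and $x$ refers to a standard frame of~$j^*\Lambda^+S^4$.
\end{proposition}

\begin{proof}
By~\eqref{eq: G2split}, the given form makes $TM\oplus\bbR$ a $\Gtwo$-bundle. By~\eqref{eq: G2onE}, so is $TS^4\oplus\Lambda^+S^4$. The only nonzero homotopy group of~$\Gtwo$ below degree~$6$ is $\pi_3=\bbZ$. Hence $\Gtwo$-bundles over a $6$-complex are classified by a class in $H^4(\,\cdot\,,\bbZ)$, whose product with~$-2$ is~$p_1$. For the first bundle this class is~$c_2(M)$. For the second it is twice a generator, since $p_1(\Lambda^+S^4)=4$.

The Wu classes of a closed spin $6$-manifold vanish in positive degree. So $w_4(M)=0$, which means that $c_2(M)$ is even, and $\mathrm{Sq}^2$ vanishes on~$H^4(M,\bbZ_2)$. By Steenrod's theorem~\cite{St}, the latter implies that every class in $H^4(M,\bbZ)$ is pulled back from the generator of~$H^4(S^4,\bbZ)$. There are therefore a map $f:M\to S^4$ and a $\Gtwo$-isomorphism
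\[
\Xi_0:TM\oplus\bbR\to f^*(TS^4\oplus\Lambda^+S^4).
\]

Its $TS^4$-component consists of a homomorphism $A_0:TM\to f^*TS^4$ and a section~$v_0$ of~$f^*TS^4$. The rank of~$A_0$ is at least~$3$, and where it equals~$3$ the vector~$v_0$ spans the cokernel. Choose a metric~$g$ on~$M$ and use connections to split $2$-jets. Then $(f,A_0,-g\otimes v_0)$ consists of regular jets and fold jets. Ando's theorem gives a homotopy $(f_s,A_s,S_s)$ from it to the $2$-jet of a fold map~$\pi$.

Where $A_s$ has rank~$3$, the form~$S_s$ is a nondegenerate quadratic form on the $3$-dimensional kernel, with values in the cokernel. Orient the cokernel so that this form has at least two negative eigenvalues. By a partition of unity, extend~$v_0$ to sections~$v_s$ that are positive in these cokernels. The pairs~$(A_s,v_s)$ are epimorphisms, so they lift to a homotopy of linear isomorphisms~$\Xi_s$. Write $\Xi_1|_{TM}=(\d\pi,\Theta)$. Then $\Theta$ is injective on $\ker\d\pi$ at every point.

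Near~$C$, choose a section~$x$ that vanishes on~$C$ and has derivative~$\Theta$ on the normal bundle $\ker\d\pi|_C$. Near~$C_0$ this can be done in the form~\eqref{eq: deffold}. Indeed, the Morse lemma with parameters gives $\pi=j(c,-|y|^2)$ for some metric on the normal bundle. After a homotopy, $\Theta$ is an isometry for this metric. Finally, $j^*\Lambda^+S^4$ is trivial because $\pi(C_0)\ne S^4$.

At regular points near~$C$, the fiberwise derivative of~$x$ is close to~$\Theta$. Gromov's theorem on $M\setminus C$ extends~$x$ to all of~$M$, so that $\iota=(\pi,x)$ is an immersion and $\d\iota$ is homotopic to~$(\d\pi,\Theta)$ through monomorphisms with first component~$\d\pi$. Carry the coorientation defined by the summand~$\bbR$ along these homotopies. Along~$C$ it agrees with~$v_1$, as~\eqref{eq: deffold} requires.

Pulling back the $\Gtwo$-form by all these monomorphisms gives a homotopy from the given definite form to the pullback of~\eqref{eq: G2onE}. On $M\setminus C$ one may then let $\tau$ decrease to~$0$.
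\end{proof}

\subsection{Three modifications}

\begin{lemma}[Adjusting a fold]\label{lem: adjust}
By changing~$x$ in an arbitrarily small neighborhood of an indefinite fold, one can make $F_{xx}$ admissible along that fold.
\end{lemma}

\begin{proof}
Near the fold~$C_1$, the map~$\pi$ factors through an immersed $4$-dimensional thickening of~$C_1$. Write $x=x_0+\xi$, where $x_0$ is pulled back from the thickening and $\xi$ vanishes on~$C_1$.

Replacing $\xi$ by~$-\xi$ preserves the oriented tangent planes of the fibers, and hence preserves~$n$. It replaces $F(\xi,w)$ by $-F(-\xi,w)$, and so changes the sign of~$F_{xx}$. Thus the signature of~$F_{xx}$ can be made~$(2,1)$. Next, replacing $\xi$ by~$S\xi$, for a suitable field~$S$ of positive definite automorphisms over the thickening, makes its eigenvalues $1,1,-\varepsilon_0/2$.

Neither change affects the homotopy class of the fiberwise derivative on the punctured neighborhood. For the first, rotate each oriented tangent plane in itself through half a turn. For the second, interpolate linearly between $S$ and the identity. Gromov's theorem now joins the new section near~$C_1$ to the old one outside the given neighborhood.
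\end{proof}

\begin{lemma}[Tubes]\label{lem: tube}
Let $B=\{|w|\le2\}$ be a coordinate ball in~$X$, and let $s_0,s_1:B\to M\setminus C$ be disjoint sections of~$\pi$, called the \emph{feet}. One can perform a $0$-surgery on the cooriented immersion~$\iota$, in an arbitrarily small neighborhood of the feet, with the following effect on the fibers.
\begin{enumerate}
\item[(a)] For $|w|<1$, two small discs about the feet are replaced by an annulus.
\item[(b)] For $|w|\ge1$, they are replaced by two other discs, called the \emph{fingers}. For $|w|=1$, the tips of the fingers meet at an indefinite fold along which $F_{xx}$ is admissible. There are no other new critical points.
\item[(c)] If $H>0$ along~$s_0$, then $H>0$ at all regular points of the finger at~$s_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $B$ is contractible, there is a smooth family of immersed arcs in the spaces~$\Lambda^+_wX$ that join the images of the feet, leaving each in the direction of its normal~$n$. Thicken them to immersed coordinates~$(s,y)$, with $s$ near~$[0,1]$ and $y$ near $0\in\bbR^2$, in which the two surfaces are $\{s=0\}$ and $\{s=1\}$.

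Choose $U$ so large that $|\d y|^2-U^{-2}\d s^2$ is admissible at every point of the arcs, and take $R$ small. Let $h_0,h_1$ vanish on~$[R,\infty)$, have negative derivative on~$(0,R)$, and satisfy $h_i(\varrho)=a_i-U\varrho$ near~$0$, where $a_0+a_1=1$. Replace the two sheets by
\[
\{s=h_0(\varrho)\}\cup\{s=1-h_1(\varrho)\},\qquad\varrho^2=|y|^2+R^2(|w|^2-1)\ge0 .
\]
This is the double of the exterior of a ball in $(y,w)$-space, so it is a $0$-surgery. Where $\varrho>0$, both parts are graphs over~$(y,w)$, and $\pi$ is regular on them. Near $\varrho=0$, their union is the zero set of
\[
F=|y|^2-U^{-2}(s-a_0)^2+R^2(|w|^2-1),
\]
and $\d F$ gives the correct coorientation on both. This proves (a) and~(b). For~(c), take $h_0$ from Lemma~\ref{lem: bend}, applied with $z=s$ to the mean curvature operator and the family of all $2$-planes.
\end{proof}

\begin{lemma}[Frizzing]\label{lem: frizz}
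Let $X$ be closed, and let $V$ be an open set of regular points of a cooriented immersion into~$\Lambda^+X$. Suppose that each point of~$V$ lies on a section $X\to V$ of~$\pi$, and that $\{H\le0\}$ is a compact subset of~$V$. Then $x$ can be changed, successively in tubular neighborhoods of finitely many such sections, so that $H>0$ at all regular points.
\end{lemma}

\begin{proof}
Let $D=\{r\le1\}\subset V$ be a bundle of discs in the fibers, centered on a section, with polar coordinates~$(r,\phi)$. Let $E$ be a closed set at whose regular points $H>0$. It suffices to change~$x$ near~$D$ so that $H>0$ on $E\cup\{r\le\frac12\}$. The lemma then follows by covering $\{H\le0\}$ with finitely many sets $\{r<\frac12\}$ and starting with the complement of their union as~$E$.

First subtract from~$x$ a large multiple of~$r^2n$, cut off at a very small radius. This change is $C^1$-small and makes $H>0$ on $\{r\le r_0\}$ for some $r_0>0$.

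On $r_0\le r\le1$, write $x_r=p+b\,e$, where $p$ is parallel to~$x_\phi$, $e$ is a unit vector perpendicular to~$x_\phi$, and $b>0$. Choose a positive, even, $2\pi$-periodic function~$\lambda$ such that $\lambda(0)=1$ and $\lambda(s)\cos s$ has mean~$1$. The loop
\[
\gamma(s)=p+b\,\lambda(s)\,(\cos s\;e-\sin s\;n)
\]
starts at~$x_r$ and has mean~$x_r$. For large~$m$ with $m(1-r_0)\in2\pi\bbZ$, put $s=m(r-r_0)$ and
\[
x'=x+\frac1m\int_0^{s}(\gamma-x_r).
\]
This has the same $1$-jet as~$x$ at $r=r_0$ and at $r=1$. Moreover,
\[
x'_\phi=x_\phi+O(m^{-1}),\qquad x'_r=\gamma(s)+O(m^{-1}),\qquad x'_{rr}=m\gamma'(s)+O(1),
\]
and the other second derivatives are bounded. So $x'$ is a fiberwise immersion with normal $\sin s\;e+\cos s\;n+O(m^{-1})$ and mean curvature $m/(b\lambda)+O(1)$, which is positive. Smooth the two corners by Remark~\ref{rem: corner}. This keeps $H>0$ near $r=r_0$, and at the points of~$E$ near $r=1$.
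\end{proof}

The same proof applies when $X$ is replaced by a point. A change inside a disc preserves the regular homotopy class of a surface in~$\bbR^3$, by the Smale--Hirsch theorem and the vanishing of $\pi_2(\SO(3))$. Hence every closed cooriented immersed surface in~$\bbR^3$ is regularly homotopic to one with $H>0$; compare~\cite{LM2}.

\subsection{Caps}
Two features of the immersion in Proposition~\ref{prop: fold} prevent a direct use of Lemma~\ref{lem: frizz} and Theorem~\ref{thm: criterion}. The fibers near a definite fold have spherical components. Also, $\pi$ has no global sections, since $\Lambda^+S^4$ has no nowhere zero section. The next proposition makes the form positive near the definite folds and near one whole fiber. The latter will allow the base to be changed.

\begin{proposition}\label{prop: caps}
After connected sums of~$M$ with copies of $S^1\times S^5$, there is a cooriented immersion $\iota:M_1\to\Lambda^+S^4$, with $\pi$ a fold map and $F_{xx}$ admissible along~$C$, that induces the given spin structure on the summand~$M$. In addition, there are compact sets $G'\subset\operatorname{int}G$ and~$G$, each a union of components of fibers, such that:
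\begin{enumerate}
\item[(a)] the interior of~$G'$ contains the definite folds and the preimage of a closed round ball $D_\infty\subset S^4$;
\item[(b)] $\iota^*\d\beta$ is positive on $G\setminus C$;
\item[(c)] $G\setminus G'$ consists of nonsingular fiber components of genus at least~$2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with Proposition~\ref{prop: fold}. Let $\Pi\subset\bbR^2$ be a disc with two holes. Choose a Morse function~$u$ on~$\Pi$ that is constant and maximal on the boundary, and whose only critical points are one minimum and two saddles. After a diffeomorphism, its Hessian at the saddles has eigenvalues $1$ and~$-\varepsilon_0/2$.

For large~$m$, the eigenvalues $q_+\ge q_-$ of $\nabla^2u+m\,\d u^2$ satisfy $q_+>0$ and $q_->-\varepsilon_0q_+$. Near the critical points this holds already for $m=0$ and is preserved as $m$ grows. Elsewhere $q_+\to\infty$ while $q_-$ is bounded below. Consequently, for large~$m'$, the function
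\[
Q_0(x)=e^{mu(x_1,x_2)}+m'x_3^2
\]
has admissible Hessian everywhere on $\Pi\times\bbR$. For~$c$ slightly less than the boundary value of~$e^{mu}$, the set $W=\{Q_0\le c\}$ is a handlebody of genus~$2$.

For small $\epsilon>0$, choose a Morse function~$Q$ on $\{|x|\le a\}$ that equals $\epsilon^2Q_0(x/\epsilon)$ on~$\epsilon W$ and equals~$|x|^2$ near the boundary. On the connected cobordism in between, let it have values between $\epsilon^2c$ and~$a^2$ and critical points of index $1$ and~$2$ only. Replace~\eqref{eq: deffold} by $t+Q(x)=0$.

All definite folds now lie in $G_0=C_0\times\epsilon W$, which is a union of fiber components. The components near its boundary have genus~$2$. On~$G_0$ one has $F_x=O(\epsilon)$, the $2$-jet of~$F$ is bounded, and $F_{xx}$ stays in a fixed compact set of admissible forms. By Lemma~\ref{lem: critical}, $\iota^*\d\beta$ is positive on $G_0\setminus C$ if $\epsilon$ is small.

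For small~$\epsilon$ there is a regular value $\infty\notin\pi(G_0)$. Using Lemma~\ref{lem: tube} over a small ball centered at~$\infty$, add two tubes to each component of $\Sigma=\pi^{-1}(\infty)$. This produces~$M_1$. Next deform~$x$ over a smaller ball, running a regular homotopy of~$\Sigma$ in the radial direction. In this way, arrange that near~$\infty$ the immersion has the form~\eqref{eq: inner} in a conformal chart, with $H>0$. By Lemma~\ref{lem: inner}, $\iota^*\d\beta$ is then positive on the preimage~$G_\infty$ of a closed ball about~$\infty$.

Let $G=G_0\cup G_\infty$, and obtain~$G'$ by slightly decreasing~$c$ and the radius of the last ball. Apply Lemma~\ref{lem: adjust} to the folds outside~$G$, all of which are indefinite. Each modification took place near a submanifold of codimension at least~$3$, so the spin structure on the summand~$M$ is unchanged.
\end{proof}

\subsection{Connecting the fibers}
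Let $X=\bbC\bbP^2$, with a metric that is flat near the closure of a round ball~$B_0$. Let $Z\subset\Lambda^+X$ be the unit sphere bundle, cooriented outward. Since $X$ is almost complex, $Z\to X$ has a section~$s_*$.

\begin{proposition}\label{prop: connect}
There is a manifold $M_2=M\,\#\,Z\,\#\,k(S^1\times S^5)$ that satisfies the hypotheses of Theorem~\ref{thm: criterion}, with the given spin structure on the summand~$M$.
\end{proposition}

\begin{proof}
Identify $S^4\setminus D_\infty$ with~$B_0$ by an orientation-preserving conformal map. This does not affect~$\beta$, the sign of~$H$, or admissibility. The disjoint union of~$Z$ and $M_1\setminus\pi^{-1}(D_\infty)$ is then immersed in~$\Lambda^+X$, and the pullback of~$\beta$ extends over $M_1\sqcup Z$.

\emph{Choice of tubes.}
Let $N$ be a small open neighborhood of the folds outside~$G$, and put $E=M_1\setminus(N\cup\operatorname{int}G)$. These folds are indefinite, and every component of the regular part of a level set of an indefinite quadratic form is unbounded. So each regular point outside~$G$ can be joined to~$E$ within the regular part of its fiber.

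Cover the compact set~$E$ by finitely many boxes in $M_1\setminus(G'\cup C)$. A box is a product of a closed disc and a closed ball in~$X$, on a neighborhood of which $\pi$ is the projection. Cover the base of each box by open balls of a small radius~$d$, with $d$-separated centers. Cover $X$ itself twice in the same way. Each doubled ball meets a bounded number of the other doubled balls, with a bound independent of~$d$.

Over the double of each ball belonging to a box, choose a constant section~$s_0$ of that box and a section~$s_1$ of~$Z$. Over the double of each of the remaining balls, choose two sections of~$Z$. All these feet are to have diameter~$O(d)$, to be pairwise disjoint, and to miss~$s_*$. They can be chosen one at a time, because the earlier choices exclude only a bounded number of sets of diameter~$O(d)$ from a disc or sphere of fixed size.

The compact set $\{H\le0\}$ misses~$G$, by Lemma~\ref{lem: regular}(c). So, for small~$d$, each foot in~$M_1$ either misses~$G$ or lies in $\{H>0\}$. Attach all the tubes by Lemma~\ref{lem: tube}, using part~(c) in the second case. The result is a connected sum~$M_2$ of the stated form. (If $E$ is empty, first add any one box outside $G'\cup C$, so that $M_2$ is connected.) The set~$G'$ is untouched, and $F_{xx}$ is admissible along the whole critical set.

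\emph{Mean curvature.}
Let $V$ be the open set of regular points that can be joined to~$s_*$ within the regular part of a fiber. It misses~$G'$. Removing disjoint discs does not disconnect a surface. Hence $V$ contains what remains of~$Z$, what remains of the regular points of $M_1\setminus G$, all the annuli, and the regular points of all fingers whose feet miss~$G$. Every other regular point lies in~$G$ or on a finger with $H>0$. Thus $\{H\le0\}$ is a compact subset of~$V$.

Each point of~$V$ lies on a section $X\to V$. To see this, join it to~$s_*$ by an arc in its fiber, and move~$s_*$ by the flow of a vector field that is tangent to the fibers and supported near the arc. Lemma~\ref{lem: frizz} now makes $H>0$ at all regular points. It does not change~$\pi$, the immersion near $G'\cup C$, or the spin structure. This gives hypothesis~(a) of Theorem~\ref{thm: criterion}.

\emph{Genus.}
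Let $M^\circ$ be the complement in~$M_2$ of the original preimage of~$D_\infty$, and let $\Gamma=\pi(C)\cup\partial B_0$. Then hypothesis~(b) holds. Consider a fiber component over $X\setminus\Gamma$ that does not lie in~$G'$. If it meets~$s_*$, then it contains a fiber of~$Z$, less some discs, with at least two annuli attached at both ends. Otherwise it contains a component from $G\setminus G'$, less some discs. In both cases its genus is at least~$2$, which gives~(c).
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
One may assume that $M$ is connected. By Proposition~\ref{prop: connect} and Theorem~\ref{thm: criterion}, there is an exact positive form on $M\,\#\,P$, where $P=Z\,\#\,k(S^1\times S^5)$. It induces the given spin structure on the complement~$M_0$ of a ball in~$M$.

Apply Proposition~\ref{prop: surgery} inside the summand~$P$. Surgery on the circle factor, with either framing, turns $S^1\times S^5$ into~$S^6$. The manifold~$Z$ is simply connected, with $H_2(Z,\bbZ)=\bbZ^2$ and Euler characteristic~$6$. Surgery on two disjoint spheres representing a basis of~$H_2$ gives a simply connected manifold with $H_2=0$ and Euler characteristic~$2$. This is a homotopy $6$-sphere, and so it is diffeomorphic to~$S^6$~\cite{KM}.

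The result is a positive closed form~$\rho$ on~$M$ itself, unchanged on~$M_0$. It is exact, because $H^3(M,\bbR)\to H^3(M_0,\bbR)$ is injective. It is homotopic to the given definite form, by Remark~\ref{rem: spin}.

Finally, let $\sigma$ be any closed $3$-form in the class~$a$. Positivity is open and invariant under scaling. So, for a large constant~$m$, the form $m\rho+\sigma$ is positive and homotopic to~$\rho$, and it lies in the class~$a$.
\end{proof}

\end{document}
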